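# A Cantor set of eigenvalues for the Dirichlet p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $D\ge3$ and $1<p<2$ we construct a bounded domain in $\mathbb R^D$ on which the spectrum of the Dirichlet $p$-Laplacian contains a Cantor set whose least point is the second eigenvalue. So the spectrum need not be discrete or countable, and the second eigenvalue need not be isolated. The proof rests on a local form of the balanced inverse iteration of Bobkov and Galimov.

## 1. Introduction

For a bounded connected open set $\Omega\subset\mathbb R^D$, let $\sigma_p(\Omega)$ be the set of $\lambda$ for which
$$-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W^{1,p}_0(\Omega),$$
has a nonzero weak solution. This set is closed and its minimum $\lambda_1$ is isolated, so there is a second eigenvalue $\lambda_2$. If $p=2$ or $D=1$, the spectrum is a sequence tending to infinity.

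Otherwise it has been an open problem whether the spectrum is always discrete, whether it is always countable, and whether $\lambda_2$ is always isolated. See Lindqvist [15, p. 194], the survey [11] and, for the status in 2026, [3].

**Previous results.**

- Bobkov [3] proved that there is an eigenvalue outside the Ljusternik–Schnirelmann sequence when $p>2$ is close to $2$ and $\Omega$ is a rectangle close to a square. He notes that discreteness and countability remain unknown.
- Binding and Rynne [2] obtained any prescribed finite number of such eigenvalues for periodic and Neumann problems with a weight or a potential.
- Brasco and Franzina [6] found a non-discrete spectrum for a different problem, with an $L^q$ constraint, $q<p$, on disconnected sets.
- In the opposite direction, Colbrook [8] proved that the $p$-spectrum of every finite graph is finite.

We answer all three questions in the negative.

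**Theorem.** *Let $D\ge3$ and $1<p<2$. There are a bounded connected open set $\Omega\subset\mathbb R^D$ and a Cantor set $\mathcal K\subset\sigma_p(\Omega)$ with $\min\mathcal K=\lambda_2(\Omega)$.*

In particular, every interval $(\lambda_2,\lambda_2+\varepsilon)$ contains continuum many eigenvalues, so no countable family of minimax values exhausts the spectrum. The domain has infinitely many small appendages. We make no claim about smooth domains, $D=2$ or $p>2$.

**Method.** Bobkov and Galimov [5] approximate higher eigenvalues by inverse iteration. At each step they reweight the positive and negative parts of the input so that the two parts of the output have equal Rayleigh quotients. We localize this step and apply it to local minima ("wells") of the larger of the two quotients. It shows that wells survive perturbation as sets of eigenfunctions, and that they minimize the energy in a weakly attached cavity (Section 3).

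For $p<2$, an arbitrarily small cavity can have two competing minimizers (Section 4). Attaching such a cavity splits a well in two (Section 6). Repeated splitting gives the Cantor set.

## 2. Preliminaries

Fix $D\ge3$ and $1<p<2$. We work in $L^p((-2,2)^D)$, with norm $\|\cdot\|$, and extend functions by zero. Write $[\xi]=|\xi|^{p-2}\xi$ and $v=v^+-v^-$. A *$\lambda$-solution* is a weak solution of $-\Delta_pu=\lambda[u]$, with no boundary condition imposed. We use these standard facts.

**(F1)** For every $a>0$, $\lambda$-solutions satisfy local $L^a$–$L^\infty$ estimates. A $\lambda$-solution in $W^{1,p}$ of a ball with bounded trace is bounded. Nonnegative $V$ with $|\Delta_pV|\le CV^{p-1}$ satisfy Harnack's inequality [18]. The strong maximum principle and Hopf's lemma hold [19].

**(F2)** Bounded solutions of $-\Delta_py=f\in L^\infty$ satisfy $C^{1,\gamma}$ estimates in the interior, and up to smooth boundary portions carrying smooth Dirichlet data [10, 14, 17].

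**(F3)** $\lambda_1(O)\ge c|O|^{-p/D}$. A function in $W^{1,p}(\mathbb R^D)$ lies in $W_0^{1,p}(O)$ exactly when it vanishes quasi-everywhere off $O$. Points have zero $p$-capacity in dimension at least two [12].

**(F4)** The first eigenfunction of a bounded convex domain is log-concave. This is [16] for smooth domains, and follows in general by exhaustion.

**(F5)** For connected $\Omega$, let $R(v)=\|\nabla v\|^p/\|v\|^p$. Then $\lambda_2$ is the minimum of $\max\{R(v^+),R(v^-)\}$ over sign-changing $v\in W_0^{1,p}(\Omega)$ [4, Prop. 4.2]. Also $\max R\ge\lambda_2$ on the image of any odd continuous map $S^1\to W_0^{1,p}(\Omega)\setminus\{0\}$ [1]. Second eigenfunctions change sign.

The next lemma is the usual Díaz–Saá argument [9].

**Lemma 1.** *Let $\lambda<\lambda_1(O)$ and let $u,v\in W^{1,p}(O)$ be bounded $\lambda$-solutions. If $v^-\in W_0^{1,p}(O)$, then $v\ge0$. If $u,v>0$ and $(u-v)^+\in W_0^{1,p}(O)$, then $u\le v$.*

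*Proof.* For the first claim, test with $v^-$. For the second, put $\phi=((u+\tau)^p-(v+\tau)^p)^+$. Test the two equations with $\phi/(u+\tau)^{p-1}$ and $\phi/(v+\tau)^{p-1}$, and subtract. The right side tends to $0$ as $\tau\downarrow0$. The left side is the integral over $\{u>v\}$ of two nonnegative Picone remainders. By Fatou's lemma, $u/v$ is locally constant on $\{u>v\}$. Any component of this set is therefore a component of $O$. On it, $u-v$ is a Dirichlet eigenfunction with eigenvalue $\lambda<\lambda_1(O)$, which is impossible. ∎

### Energies

An *energy* is a functional
$$E_{O,m}(v)=\int|\nabla v|^p+\int_\Sigma m|v|^p\,dS\quad\text{for }v\in W_0^{1,p}(O),$$
equal to $+\infty$ elsewhere in $L^p$. Here $O\subset(-2,2)^D$ is open, $\Sigma$ is a sphere and $0\le m\in L^\infty(\Sigma)$. We write $E_O$ when $m=0$. Put $R(v)=E(v)/\|v\|^p$ and
$$\langle Av,\phi\rangle=\int[\nabla v]\cdot\nabla\phi+\int_\Sigma m[v]\phi\,dS .$$
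An eigenfunction of $E$ is a nonzero solution of $Au=\lambda[u]$ in $W_0^{1,p}(O)$. It satisfies $E(u^\pm)=\lambda\|u^\pm\|^p$ and, by Moser iteration, $\|u^\pm\|_\infty\le C(\lambda)\|u^\pm\|$.

We write $E_j\to E$ for $\Gamma$-convergence in $L^p$. By Rellich's theorem, sequences of bounded energy are precompact. We have $E_{O_j}\to E_O$ if $O_j\uparrow O$. By (F3), $E_{O\cup B(x,\delta)}\to E_O$ as $\delta\to0$.

Surface terms are only a temporary device. They are removed by a sieve of Cioranescu–Murat type [7].

**Lemma 2.** *Let $m$ be bounded, continuous and positive on $\Sigma\cap O$, and zero elsewhere. Then $E_{O,m}=\lim_{\tau\to0}E_{O^\tau}$, where $O^\tau$ is $O$ minus finitely many disjoint closed balls. These balls lie in $O$, are centred on $\Sigma$, and have radii $o(\tau)$.*

*Proof.* Take a maximal $\tau$-separated set $\{x_i\}\subset\Sigma$, with Voronoi cells $\Sigma_i$. Keep the indices with $B(x_i,3\tau)\subset O$. Let $\kappa r^{D-p}$ be the $p$-capacity of a ball of radius $r$. Remove $\overline B(x_i,r_i)$, where $\kappa r_i^{D-p}=m(x_i)|\Sigma_i|$. Then $r_i=O(\tau^{(D-1)/(D-p)})=o(\tau)$. The balls $B_i=B(x_i,\tau/2)$ are disjoint, and their total volume tends to $0$.

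For the upper bound, it suffices by density to treat $v\in C_c^\infty(O)$. In each $B_i$, multiply $v$ by the radial capacitary cutoff that is $0$ on the hole and $1$ on $\partial B_i$. This cutoff has energy $(1+o(1))m(x_i)|\Sigma_i|$. So the total energy tends to $E_{O,m}(v)$.

For the lower bound, let $v_\tau\to v$ with bounded energy. By weak lower semicontinuity, the complement of $\bigcup B_i$ contributes at least $\int|\nabla v|^p$ in the limit. Let $c_i$ be the mean of $v_\tau$ on $\partial B_i$. Spherical averaging and the scaled trace inequality give
$$\int_{B_i}|\nabla v_\tau|^p\ge m(x_i)|\Sigma_i||c_i|^p,\qquad \int_{\Sigma_i}|v_\tau-c_i|^p\,dS\le C\tau^{p-1}\int_{B(x_i,2\tau)}|\nabla v_\tau|^p .$$
The larger balls have bounded overlap, and the traces of $v_\tau$ converge in $L^p(\Sigma)$. Hence $\sum m(x_i)|\Sigma_i||c_i|^p\to\int_\Sigma m|v|^p\,dS$. ∎

## 3. Balanced inverse iteration and wells

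For $v\in L^p$, let $w=Tv$ be the solution of $Aw=[v]$, that is, the minimizer of $E(w)/p-\int[v]w$. The map $T$ is odd, $1$-homogeneous and order preserving, and
$$E(w^\pm)=\pm\int[v]\,w^\pm .\tag{1}$$
If $E_j\to E$ and $v_j\to v$, then $T_jv_j\to Tv$, by convergence of minimizers. By (1), the energies of the positive and negative parts also converge. The eigenvalue equation reads $Tu=\lambda^{-1/(p-1)}u$. So unit-norm eigenfunctions of $E_j$ with bounded eigenvalues subconverge, together with their eigenvalues, to eigenpairs of $E$.

We need the descent property [5, Prop. 4.1]: for $v\neq0$ of finite energy,
$$R(Tv)\le R(v),\quad\text{with equality only if $v$ is an eigenfunction.}\tag{2}$$
Indeed, Hölder's inequality gives $E(w)\le\|v\|^{p-1}\|w\|$ and $\|v\|^p=\langle Aw,v\rangle\le E(w)^{1-1/p}E(v)^{1/p}$. These imply the inequality. Equality in the first forces $w$ to be a positive multiple of $v$.

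For sign-changing $v$ put
$$F(v)=\max\{R(v^+),R(v^-)\},\qquad \pi v=\frac{v^+}{\|v^+\|}-\frac{v^-}{\|v^-\|}.$$
Then $F(\pi v)=F(v)$, and $\pi v$ lies in the closed set $X=\{v:\|v^+\|=\|v^-\|=1\}$. On $X$, the sublevel sets of $F$ are compact. If $E_j\to E$, then $F_j$ $\Gamma$-converges to $F$ on $X$. This is because $E_j(v)=E_j(v^+)+E_j(v^-)$, so a recovery sequence recovers each part separately.

Call a sign-changing eigenfunction $u$ *linked* if $u^+$ is not an eigenfunction. In that case $Au^+-\lambda[u^+]=Au^--\lambda[u^-]\ne0$. Consequently,
$$\text{for }a,b>0,\quad au^+-bu^-\text{ is an eigenfunction only if }a=b.\tag{3}$$

**Definition.** A *well* of $E$ at level $\lambda$ is a nonempty compact set $\mathcal M\subset L^p$ of unit-norm linked eigenfunctions with eigenvalue $\lambda$, such that $\pi\mathcal M$ has a closed neighbourhood $\mathcal N$ in $X$ with $F>\lambda$ on $\mathcal N\setminus\pi\mathcal M$.

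In Lemmas 3–5, $\mathcal M$ is such a well and $E_j\to E$.

**Lemma 3 (local balancing).** *If $v_j\to u\in\mathcal M$, there are $a_j\to1$ such that, for large $j$,*
$$\min_{\mathcal N}F_j\le R_j\big(T_j(a_jv_j^+-v_j^-)\big).$$

*Proof.* Let $w=w(a)=T(au^+-u^-)$ and $c=\lambda^{-1/(p-1)}$, so that $w(1)=cu$. Take $a\neq1$ so close to $1$ that $w$ changes sign and $\pi w\in\mathcal N$.

We claim that $F(w)>\lambda$. Otherwise $\pi w\in\pi\mathcal M$, so $R(w)=\lambda=R(au^+-u^-)$. This contradicts (2) and (3).

If $a>1$, then $au^+-u^-\ge au$, so $w\ge acu$. By (1),
$$E(w^+)\le\int(au^+)^{p-1}w^+\le\lambda\|w^+\|^p .$$
Thus $R(w^+)\le\lambda<R(w^-)$. If $a<1$, then $w\le cu$, and in the same way $R(w^-)\le\lambda<R(w^+)$.

Fix a small $\tau>0$. For large $j$, the function $w_j(a)=T_j(av_j^+-v_j^-)$ changes sign for all $|a-1|\le\tau$. The continuous function $R_j(w_j(a)^+)-R_j(w_j(a)^-)$ has opposite signs at $a=1\pm\tau$, so it has a zero in between. Letting $\tau\to0$ slowly gives zeros $a_j\to1$. Then $\pi w_j(a_j)\in\mathcal N$ for large $j$, and $F_j(w_j(a_j))=R_j(w_j(a_j))$. ∎

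**Lemma 4 (continuation).** *For large $j$, the minimizers of $F_j$ on $\mathcal N$ form a set $\pi\mathcal M_j$, where $\mathcal M_j$ is a well of $E_j$ with the same neighbourhood $\mathcal N$. Its level $\mu_j$ tends to $\lambda$, and $\sup_{u\in\mathcal M_j}\operatorname{dist}(u,\mathcal M)\to0$.*

*Proof.* By $\Gamma$-convergence, $\mu_j:=\min_{\mathcal N}F_j\to\lambda$, and any sequence of minimizers $y_j$ subconverges to some $\pi u$ with $u\in\mathcal M$. Put $v_j=\|u^+\|y_j^+-\|u^-\|y_j^-$, which tends to $u$. With $a_j$ from Lemma 3, put $u_j=a_jv_j^+-v_j^-$. Then
$$\mu_j\le R_j(T_ju_j)\le R_j(u_j)\le F_j(y_j)=\mu_j .$$
By (2), $u_j$ is an eigenfunction. Also $\pi u_j=y_j$ and $u_j\to u$. For large $j$ it is linked, since otherwise $u^+$ would be a limit of eigenfunctions.

So for large $j$, every minimizer is interior to $\mathcal N$ and is the image under $\pi$ of a unit-norm linked eigenfunction. By (3), no other unit-norm eigenfunction has the same image. Let $\mathcal M_j$ be the set of these eigenfunctions. We have shown that it approaches $\mathcal M$.

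A limit of elements of $\mathcal M_j$ is an eigenfunction close to $\mathcal M$, so it changes sign, and its image is a minimizer. Hence it belongs to $\mathcal M_j$, and $\mathcal M_j$ is compact. ∎

We call $\mathcal M_j$ the *continuation* of $\mathcal M$. For a ball $B$ write
$$J(z)=\int_B\big(|\nabla z|^p-\lambda|z|^p\big).$$

**Lemma 5 (minimality in a cavity).** *Suppose $B$ lies in the open set of every $E_j$, and the surface terms are carried by $\partial B$. Let $u_j\in\mathcal M_j$ and $\varepsilon_j\downarrow0$, and suppose $u_j/\varepsilon_j\to z$ in $C^1_{\rm loc}(B)$, with $z\in W^{1,p}(B)$. Then $z$ minimizes $J$ on $z+W_0^{1,p}(B)$.*

*Proof.* We may assume $u_j\to u\in\mathcal M$. Take $\phi\in C_c^\infty(B)$, and put $v_j=u_j+\varepsilon_j\phi$ and $I_j=E_j-\mu_j\|\cdot\|^p$. Since $I_j(u_j^\pm)=0$,
$$I_j(v_j^\pm)=O(\varepsilon_j^p),\qquad I_j(v_j^+)+I_j(v_j^-)=\varepsilon_j^p\big(J(z+\phi)-J(z)+o(1)\big).$$
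Lemma 3 and (2) give $a_j\to1$ with
$$0\le I_j(a_jv_j^+-v_j^-)=a_j^pI_j(v_j^+)+I_j(v_j^-).$$
Dividing by $\varepsilon_j^p$ gives $J(z+\phi)\ge J(z)$. The claim follows by density. ∎

## 4. A bistable problem in a small ball

Fix $\lambda>0$. Put $k=4/(p(2-p))$ and fix an integer $N\ge2\pi pk$. Let $(r,\theta)$ be polar coordinates in the $(x_1,x_2)$-plane. Choose $r_0$ so that the sector $S=\{0<r<r_0,\ 0<\theta<\pi/N\}$ has first eigenvalue $\lambda$.

Let $W>0$ be its first eigenfunction. Extend $W$ to the disc $\{r<r_0\}$ by odd reflections. The origin has zero capacity, so $W$ is a $C^1$ $\lambda$-solution in the disc. We also regard $W$ as a function of $x\in\mathbb R^D$ that is independent of $x_3,\dots,x_D$.

Let $B=B(0,\rho)\subset\mathbb R^D$. Take any $\rho<r_0/2$ so small that $\lambda_1(B)>\lambda$ and $|W|$ has no maximum point with $r\le\rho$.

**Lemma 6.** *$W$ does not minimize $J$ on $W+W_0^{1,p}(B)$.*

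*Proof.* Choose $\phi\in C_c^\infty(B)$ equal to $1$ on the product of a disc $d=\{r<r_1\}$ and a ball in $\mathbb R^{D-2}$. Put $\Psi(t)=\int_d(|W|+t)^{p-2}$. All integrals written below are planar.

*(a) $\Psi(t)\to\infty$ as $t\downarrow0$.* Let $\zeta=(r+\tau)^{-k}$, so that $|\nabla\zeta|\le k\zeta/r$. Put
$$A_1=\int_S\zeta^p|\nabla W|^p,\qquad A_2=\int_S\zeta^pW^pr^{-p}.$$
Poincaré's inequality in $\theta$ gives $A_2\le(\pi/N)^pA_1$. Testing the equation with $\zeta^pW$ therefore gives
$$A_1\le\frac{pk\pi}{N}A_1+\lambda\int_S\zeta^pW^p .$$
Hence $A_2\le A_1\le2\lambda\int_S\zeta^pW^p$. The part of the last integral where $r^p<1/(4\lambda)$ is absorbed by $A_2$. The rest is bounded independently of $\tau$. Letting $\tau\to0$, we get $\int_d|W|^pr^{-kp}<\infty$. By Hölder's inequality and the choice of $k$,
$$\infty=\int_dr^{-2}\le\Big(\int_d|W|^pr^{-kp}\Big)^{1-p/2}\Big(\int_d|W|^{p-2}\Big)^{p/2}.$$
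This proves (a).

*(b) $\Psi(t)\le Ct^{p-2+a}$ for some $a>0$.* Harnack chains give $W\ge c\operatorname{dist}(\cdot,\partial S)^b$ in $S$ for some $b$. So $|W|^{-a}$ is integrable for some $a\in(0,2-p)$. Now use $(|W|+t)^{p-2}\le|W|^{-a}t^{p-2+a}$.

*(c) The second difference.* By (F4), $|\nabla W|/W\ge(2r_0)^{-1}\log(\max W/W)$ in $S$. So for every $M>1$ we have $|\nabla W|\ge M|W|$ near the origin. Together with Hopf's lemma on the rays, the same inequality gives $\nabla W\ne0$ for $0<r\le\rho$.

The expression $|\xi+\eta|^p+|\xi-\eta|^p-2|\xi|^p$ is comparable to $(|\xi|+|\eta|)^{p-2}|\eta|^2$. Therefore
$$\begin{aligned}\frac{J(W+t\phi)+J(W-t\phi)-2J(W)}{t^2}&\le C\int_{r<\rho}(|\nabla W|+t)^{p-2}-c\Psi(t)\\&\le C_M+CM^{p-2}\Psi(t/M)-c\Psi(t),\end{aligned}$$
where $c,C>0$ do not depend on $M$ or $t$.

Fix $M>1$ with $M^a>2C/c$. There are arbitrarily small $t$ with $CM^{p-2}\Psi(t/M)\le\frac c2\Psi(t)$. Otherwise we would have $\Psi(M^{-n}t_0)\ge(cM^{2-p}/2C)^n\Psi(t_0)$ for some $t_0$ and all $n$, contradicting (b). Along these $t$, the right side tends to $-\infty$ by (a). ∎

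For $\alpha,\beta\ge0$ put $G_{\alpha,\beta}=\alpha W^+-\beta W^-$. Let $Z(\alpha,\beta)$ be the set of minimizers of $J$ on $G_{\alpha,\beta}+W_0^{1,p}(B)$. It is nonempty because $\lambda<\lambda_1(B)$. If $(\alpha_n,\beta_n)\to(\alpha,\beta)$, then elements of $Z(\alpha_n,\beta_n)$ subconverge to an element of $Z(\alpha,\beta)$, in $L^p(B)$ and locally uniformly.

The next lemma says that the minimizers must jump as $\alpha/\beta$ increases.

**Lemma 7.** *There is $L>1$ with the following property. For every compact $\Pi\subset(0,\infty)^2$, the set $\bigcup_\Pi Z(\alpha,\beta)$ is the union of two disjoint compact sets $\mathcal Z_\pm\subset L^p(B)$. For $(\alpha,\beta)\in\Pi$, we have $Z(\alpha,\beta)\subset\mathcal Z_+$ if $\alpha\ge L\beta$, and $Z(\alpha,\beta)\subset\mathcal Z_-$ if $\beta\ge L\alpha$.*

*Proof.* We have $J(z\vee z')+J(z\wedge z')=J(z)+J(z')$. So if two minimizers have ordered boundary data, their maximum is a minimizer for the larger data and their minimum is a minimizer for the smaller data.

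Let $\mathcal G$ be the group of rotations of the $(x_1,x_2)$-plane by multiples of $2\pi/N$. Put
$$\hat z=\max_{g\in\mathcal G}z\circ g,\qquad z^*(x)=-z(x_1,-x_2,x_3,\dots,x_D).$$
If $z\in Z(\alpha,\beta)$, then $\hat z\in Z(\alpha,\beta)$. So the set $\mathcal L$ of $\mathcal G$-invariant elements of $Z(1,1)$ is nonempty. It is compact, and closed under $\vee$, $\wedge$ and the order-reversing involution $*$.

The compact set $\{w\in\mathcal L:w\le w^*\}$ contains $y\wedge y^*$ for every $y\in\mathcal L$. Choose $w$ in this set maximizing $\int_Bw$.

Suppose $w=w^*$. Then $w$ is odd across every nodal hyperplane of $W$. Lemma 1 and the strong maximum principle, applied in each wedge, give $w=W$. This contradicts Lemma 6. So there are $x_0\in B$ and $c_0\in\mathbb R$ with
$$w(x_0)<c_0<w^*(x_0).$$

If $y\in\mathcal L$ and $w\le y\le w^*$, then $y\wedge y^*\ge w$. Maximality gives $y\wedge y^*=w$, and hence $y\vee y^*=w^*$. So $y(x_0)$ equals $w(x_0)$ or $w^*(x_0)$.

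Now let $z\in Z(\alpha,\beta)$ with $\min\{\alpha,\beta\}=1$. Then $G_{\alpha,\beta}$ and $W$ are ordered. It follows that
$$y=(\hat z\wedge w^*)\vee w=(\hat z\vee w)\wedge w^*$$
belongs to $\mathcal L$. Hence $\hat z(x_0)\ne c_0$. By homogeneity,
$$\ell(z):=\hat z(x_0)-c_0\min\{\alpha,\beta\}\ne0\qquad\text{for all }z\in Z(\alpha,\beta),\ \alpha,\beta>0 .$$
Since $z$ determines $(\alpha,\beta)$, the sets $\mathcal Z_\pm=\{\pm\ell>0\}$ are well defined, disjoint and compact.

Finally, let $\alpha=1$ and $\beta\to0$. The minimizers subconverge to elements of $Z(1,0)$, which are positive in $B$ by Lemma 1 and the strong maximum principle. So $\ell>0$ when $\alpha/\beta$ is large. Likewise $\ell<0$ when $\beta/\alpha$ is large. ∎

## 5. The initial domain

Let $Q_\pm=\{0<\pm x_1<1\}\times(0,1)^{D-2}\times(-1,0)$. Let $\Omega_0$ be the union of these two cubes and a ball of small radius $\tau$ about the centre of their common face.

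Put $t_n=\frac12+2^{-n-1}$ for $n\ge1$, and $t_\infty=\frac12$. Choose open intervals $I_n\subset(\frac12,1)$ around $t_n$ with disjoint closures. Define
$$U_n=(-1,1)\times I_n\times(0,1)^{D-2},\qquad x_n^\pm=(\pm\tfrac12,t_n,\tfrac12,\dots,\tfrac12,0),\qquad P_n^\pm=\{x_i^\pm:n<i\le\infty\}.$$
The $n$-th appendage will lie in the box $U_n$ and will be attached at $x_n^\pm$. The compact sets $P_n^\pm$ contain the attachment points still unused after stage $n$.

A *domain of order $n$* is a connected open set $\Omega$ with $\Omega_0\subset\Omega\subset\Omega_0\cup\overline U_1\cup\dots\cup\overline U_n$. Consider an energy that agrees with $E_{\Omega_0}$ near $P_n^\pm$. A *system of order $n$* for it is a finite family of wells with two properties:

- **(G)** Every global minimizer of $F$ on $X$ lies in $\pm\pi\mathcal M$ for some well $\mathcal M$ of the family.
- **(S)** Every element $u$ of every well satisfies $\partial_Du<0$ on $P_n^+$ and $\partial_Du>0$ on $P_n^-$, with derivatives taken from below.

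Suppose $E_j\to E$, and all these energies agree with $E_{\Omega_0}$ in a fixed neighbourhood of $P_n^\pm$. Then the continuations of the wells of a system form a system for large $j$. Indeed, (G) persists by convergence of minimizers, and (S) persists by (F2).

**Lemma 8.** *For small $\tau$, the domain $\Omega_0$ has a system of order $0$ consisting of one well.*

*Proof.* Let $y$ minimize $F$ on $X$. Every nonzero $v$ in the span of $y^+$ and $y^-$ has $R(v)\le\lambda_2$. The map $T$ is odd. It is continuous into $W_0^{1,p}$, by (1) and uniform convexity. By (F5), some such $v$ has $R(Tv)\ge\lambda_2$. By (2), this $v$ is a second eigenfunction. It changes sign, so $y=\pi v$ or $y=\pi(-v)$. It is linked by the strong maximum principle.

Let $\varphi_\pm$ be the positive unit-norm first eigenfunctions of $Q_\pm$. As $\tau\to0$, the minimizers of $F$ approach those for $Q_+\cup Q_-$, which are $\pm(\varphi_+-\varphi_-)$. So for small $\tau$, the unit-norm second eigenfunctions with $\|\pi u-(\varphi_+-\varphi_-)\|\le\frac12$ form a well satisfying (G).

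To prove (S), take a sequence of such $u$ with $\tau\to0$, rescaled so that $\|u^+\|=1$. Then $u^+\to\varphi_+$ and $u\le C$. The function $V=C+1-u\ge1$ satisfies $|\Delta_pV|\le C'V^{p-1}$. Also $V\le C+1$ somewhere in a fixed interior ball of $Q_+$. Harnack chains give $V\le C''\operatorname{dist}(\cdot,\partial Q_+)^{-b}$ for some $b$. Hence $\int_{Q_+}|u|^a$ is bounded for some $a>0$.

Reflect $u$ oddly across the top face and apply (F1) and (F2). A subsequence converges in $C^1$ on compact subsets of the union of $Q_+$ and its open top face. The limit has positive part $\varphi_+>0$, so it equals $\varphi_+$. Hopf's lemma gives (S) on $P_0^+$. The argument for $P_0^-$ is the same, with $\|u^-\|=1$. ∎

We fix such a $\tau$.

## 6. Splitting a well

**Proposition 9.** *Let $\Omega$ be a domain of order $n-1$ with a system of order $n-1$. Let $\mathcal M$ be one of its wells, at level $\lambda$, and let $\vartheta>0$. Then there is a domain $\Omega'\supset\Omega$ of order $n$ with a system of order $n$ in which:*

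- *$\mathcal M$ is replaced by two wells whose levels are distinct and within $\vartheta$ of $\lambda$;*
- *every other well is replaced by one whose level differs from the old level by less than $\vartheta$.*

*Proof.* **Step 1: a cavity and two chambers.** Take $W$ and $B$ from Section 4 for this $\lambda$. Translate them so that the concentric ball $3B$ lies in $U_n$, and put $\Sigma=\partial B$.

Choose disjoint connected open sets $Y_\pm\subset U_n\setminus\overline B$. We require $Y_\pm$ to contain an upper half-ball centred at $x_n^\pm$, and also the $N$ wedges $(2B\setminus\overline B)\cap\{\pm W>0\}$. To construct them, join these pieces by two disjoint polygonal trees outside $2B$, and thicken the trees. This is where $D\ge3$ is used.

Let $\Lambda$ exceed all levels of the system by $1$. Make $|B\cup Y_+\cup Y_-|$ so small that every open set of at most twice this measure has $\lambda_1>\Lambda$. Put $O=\Omega\cup B\cup Y_+\cup Y_-$, a disjoint union.

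The given wells still form a system for $E_O$. To see this, suppose $F(v)\le\mu<\Lambda$. Then the restriction of $v^\pm$ to $\Omega$ has quotient at most $\mu$, and the inequality is strict unless $v^\pm$ vanishes off $\Omega$. If $v$ is near the image of a well of level $\mu$, then $\pi(v1_\Omega)$ must lie in that image. Both restricted quotients then equal $\mu$, so $v=v1_\Omega$. The same argument applies to global minimizers.

Fix a neighbourhood $\mathcal N$ for $\mathcal M$ as a well of $E_O$. All continuations of $\mathcal M$ below are taken in $\mathcal N$.

**Step 2: opening the chambers.** Put $O_\delta=O\cup B(x_n^+,\delta)\cup B(x_n^-,\delta)$. Then $E_{O_\delta}\to E_O$. Let $\mathcal M_\delta$ be the continuation of $\mathcal M$. Its elements vanish in $B$, since $\lambda_1(B)>\Lambda$.

We claim that there are $K\ge1$ and $\eta_\delta\to0$ with the following property. For small $\delta$ and all $u,v\in\mathcal M_\delta$, we have $\pm u>0$ in $Y_\pm$, and there are $\alpha,\beta\in[1/K,K]$ such that
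$$|u/v-\alpha|\le\eta_\delta\ \text{ in }Y_+,\qquad|u/v-\beta|\le\eta_\delta\ \text{ in }Y_- .\tag{4}$$

Fix a small $\eta>0$. By (F2), $\mathcal M$ is compact in $C^1$ of a closed lower half-ball about $x_n^+$. So as $x\to x_n^+$ from below, $u(x)/|x_D|\to-\partial_Du(x_n^+)$, uniformly in $u\in\mathcal M$. By (S), these limits form a compact subset of $(0,\infty)$.

Choose $r$ small and consider the lower half-shell $r\le|x-x_n^+|\le2r$. There, for small $\delta$, the elements of $\mathcal M_\delta$ are $C^1$-close to elements of $\mathcal M$ and vanish on $\{x_D=0\}$. So on this half-shell any $u,v\in\mathcal M_\delta$ are positive and satisfy $|u/v-\alpha|<\eta$. Here $\alpha$ is a ratio of two of the limits above, so it lies in a fixed interval $[1/K,K]$.

Now consider the union of $Y_+$, $B(x_n^+,\delta)$ and the lower half-ball of radius $2r$. This set is connected and has $\lambda_1>\Lambda$. Its boundary meets $O_\delta$ only in the outer hemisphere. Lemma 1 and the strong maximum principle give $u,v>0$ in this set. Lemma 1 then gives $(\alpha-\eta)v\le u\le(\alpha+\eta)v$. The same argument applies to $Y_-$, and the claim follows.

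**Step 3: coupling the cavity weakly.** For $u\in\mathcal M_\delta$, let $q_u$ be its derivative on $\Sigma\cap\{W\ne0\}$ along the outer normal of $B$, computed from outside $B$. By (F2) and Hopf's lemma, $q_u$ is continuous and has the sign of $W$.

Fix $v\in\mathcal M_\delta$ and put $\Sigma_\delta=\Sigma\cap\{|W|>\delta\}$. Define $s_0$ by $e^{s_0}=LK^2$, with $L$ from Lemma 7. For $|s|\le s_0$, the function
$$h_s=G_{e^s,1}/q_v$$
is continuous and positive on $\overline\Sigma_\delta$. The set $O_\delta'=O_\delta\cup\Sigma_\delta$ is open, and is connected for small $\delta$. Let $E_{\delta,\varepsilon,s}$ be the energy on $O'_\delta$ with
$$m=(\varepsilon h_s)^{1-p}\,1_{\Sigma_\delta}.$$

We have $E_{\delta,\varepsilon,s}\le E_{O_\delta}\le E_O$. As $\varepsilon\to0$, any limit of a sequence of bounded energy has zero trace on $\Sigma$. By (F3), for arbitrarily varying $s\in[-s_0,s_0]$,
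$$E_{\delta,\varepsilon,s}\to E_{O_\delta}\ \text{ as }\varepsilon\to0,\qquad E_{\delta,\varepsilon,s}\to E_O\ \text{ as }(\delta,\varepsilon)\to(0,0).\tag{5}$$
Let $\mathcal M_{\delta,\varepsilon,s}$ be the continuation of $\mathcal M$. It is also the continuation of $\mathcal M_\delta$.

We claim that there are $\omega_\delta\to0$ with the following property. For small $\delta$, all $\varepsilon<\varepsilon(\delta)$, all $|s|\le s_0$ and all $u\in\mathcal M_{\delta,\varepsilon,s}$, there are $\alpha,\beta\in[1/K,K]$ such that
$$|u/\varepsilon-G_{e^s\alpha,\beta}|\le2\omega_\delta\quad\text{on }\Sigma .\tag{6}$$

By Lemma 4, it suffices to prove (6) for large $i$ along sequences $\varepsilon_i\to0$, $s_i\to s$ and $u_i\to u\in\mathcal M_\delta$, where $u_i\in\mathcal M_{\delta,\varepsilon_i,s_i}$. Take $\alpha,\beta$ from (4) and put $G=G_{e^s\alpha,\beta}$. With $\omega_\delta=C(\eta_\delta+\delta)$,
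$$|h_sq_u-G|\le\omega_\delta\ \text{ on }\overline\Sigma_\delta,\qquad |G|\le\omega_\delta\ \text{ on }\Sigma\setminus\Sigma_\delta .$$
Choose a smooth $\psi$ on $\Sigma$ with $G+\omega_\delta<\psi<G+2\omega_\delta$. Then $\{\psi\le0\}$ is a compact subset of $\Sigma_\delta$. So $\psi$ extends to a smooth function that is supported near $\Sigma$ and whose negative part has compact support in $O'_\delta$.

Let $\mu_i$ be the eigenvalue of $u_i$. Put $f_i=\mu_i[u_i]$, which is uniformly bounded. Solve
$$-\Delta_py_i=f_i\ \text{ in }O_\delta,\qquad y_i-\varepsilon_i\psi\in W_0^{1,p}(O_\delta).$$
Then $y_i\to u$ in $L^p$. By (F2), the convergence is $C^1$ up to $\overline\Sigma_\delta$ from each side. Recall that $u=0$ in $B$. Integrating by parts on both sides of $\Sigma$, we obtain on $O'_\delta$
$$Ay_i=f_i+\big([\psi/h_{s_i}]-[q_u]+o(1)\big)\,dS|_{\Sigma_\delta},$$
where $A$ is the operator of $E_{\delta,\varepsilon_i,s_i}$ and the $o(1)$ is uniform.

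Since $\psi>h_sq_u$ on $\overline\Sigma_\delta$, we get $Ay_i\ge f_i=Au_i$ for large $i$. Also $(u_i-y_i)^+\in W_0^{1,p}(O'_\delta)$, by the choice of the extension of $\psi$. Testing with this function gives $u_i\le y_i$. So $u_i/\varepsilon_i\le\psi<G+2\omega_\delta$ on $\Sigma$. The lower bound is symmetric, and (6) is proved.

**Step 4: two types of eigenfunction.** Choose $\delta_j\downarrow0$ and $\varepsilon_j\downarrow0$ with $\varepsilon_j<\varepsilon(\delta_j)$. Take any $s_j\to s$ and $u_j\in\mathcal M_{\delta_j,\varepsilon_j,s_j}$, with eigenvalues $\mu_j\to\lambda$. Put $z_j=u_j/\varepsilon_j$ on $B$, and let $G_j$ be the function in (6). Then
$$\xi_j=(z_j-G_j-2\omega_{\delta_j})^+-(z_j-G_j+2\omega_{\delta_j})^-$$
lies in $W_0^{1,p}(B)$, and $|z_j-G_j-\xi_j|\le2\omega_{\delta_j}$.

Test the equation of $z_j$ with $\xi_j$. The $G_j$ are uniformly Lipschitz, and $|[a+b]-[a]|\le C|b|^{p-1}$. This gives
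$$\|\nabla\xi_j\|^p\le\mu_j\|\xi_j\|^p+C\|\nabla\xi_j\| .$$
Since $\mu_j\le\Lambda<\lambda_1(B)$, the sequence $\xi_j$ is bounded in $W_0^{1,p}(B)$.

So a subsequence of $z_j$ converges in $L^p(B)$ to some $z\in G_{e^s\alpha,\beta}+W_0^{1,p}(B)$, with $\alpha,\beta\in[1/K,K]$. By (F1) and (F2), it also converges in $C^1_{\rm loc}(B)$. By (5) and Lemma 5, $z\in Z(e^s\alpha,\beta)$.

Apply Lemma 7 with $\Pi=[e^{-s_0}/K,e^{s_0}K]\times[1/K,K]$, and let $d_0=\operatorname{dist}(\mathcal Z_+,\mathcal Z_-)>0$. Say that $u\in\mathcal M_{\delta_j,\varepsilon_j,s}$ has *type $\pm$* if
$$\operatorname{dist}_{L^p(B)}(u/\varepsilon_j,\mathcal Z_\pm)\le d_0/3 .$$
The sequences above were arbitrary. So we can fix a large $j$ such that, writing $\mathcal M^s=\mathcal M_{\delta_j,\varepsilon_j,s}$, the following hold.

- For each $|s|\le s_0$, every element of $\mathcal M^s$ has exactly one type.
- All elements of $\mathcal M^{s_0}$ have type $+$, and all elements of $\mathcal M^{-s_0}$ have type $-$. This uses $e^{s_0}=LK^2$.
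- For each $|s|\le s_0$, the continuations of all the wells form a system of order $n$, and their levels have moved by less than $\vartheta/2$.

**Step 5: two wells at different levels.** The energy depends continuously on $s$. By Lemma 4, the sets
$$\Theta_\pm=\{s:\mathcal M^s\text{ has an element of type }\pm\}$$
are closed, and they cover $[-s_0,s_0]$. Let $s_*=\max\Theta_-$. Then $s_*<s_0$, so $s_*\in\Theta_+$ as well.

Thus $\mathcal M^{s_*}$ is the disjoint union of two nonempty compact sets, one of each type. By (3), their images under $\pi$ are disjoint. So each is a well, and we can choose disjoint neighbourhoods $\mathcal N_\pm\subset\mathcal N$ for them. Replacing $\mathcal M^{s_*}$ by these two wells gives a system again.

Continue this system to a value $s$ slightly larger than $s_*$. Let $\mu_\pm$ be the levels of the two new wells. The minimizers over $\mathcal N$ lie in $\mathcal N_+\cup\mathcal N_-$, so $\mathcal M^s$ has level $\min\{\mu_+,\mu_-\}$.

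Suppose $\mu_-\le\mu_+$. Then the well in $\mathcal N_-$ is contained in $\mathcal M^s$. Its elements are close to elements of type $-$, so they cannot have type $+$. This gives $s\in\Theta_-$, a contradiction. Hence $\mu_+<\mu_-$.

**Step 6: removing the surface term.** Apply Lemma 2 to this energy, and take $\Omega'$ far along the approximating sequence. Removing disjoint closed interior balls preserves connectedness, so $\Omega'\supset\Omega$ is a domain of order $n$. By Lemma 4, the system continues to $E_{\Omega'}$ with arbitrarily small changes of level. In particular, the two new levels remain distinct. ∎

## 7. Proof of the Theorem

We construct domains $\Omega_0\subset\Omega_1\subset\cdots$, where $\Omega_n$ has order $n$ and carries a system of order $n$. Its wells are indexed by the leaves $\omega$ of a finite binary tree. The level of the well $\omega$ lies in the interior of a compact interval $H_\omega$ of length at most $2^{-|\omega|}$, where $|\omega|$ is the depth. The intervals of distinct leaves are disjoint.

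Lemma 8 starts the construction. At each later stage, choose a leaf $\omega$ of least depth and apply Proposition 9 to its well. Take $\vartheta$ so small that all levels stay in the interiors of their intervals. Then choose disjoint intervals $H_{\omega0},H_{\omega1}\subset H_\omega$ of the required length around the two new levels.

Let $\mathcal K_n$ be the union of the intervals of the leaves at stage $n$. Every leaf is eventually split, so $\mathcal K=\bigcap_n\mathcal K_n$ is a Cantor set. The set $\Omega=\bigcup_n\Omega_n$ is bounded, open and connected, and $E_{\Omega_n}\to E_\Omega$.

Each $\lambda\in\mathcal K$ is a limit of well levels $\mu_n\in\sigma_p(\Omega_n)$, with $\mu_n\ge\lambda_2(\Omega_n)$. The corresponding unit-norm eigenfunctions subconverge to an eigenfunction on $\Omega$ with eigenvalue $\lambda$. Hence $\mathcal K\subset\sigma_p(\Omega)$.

By (F5) and the $\Gamma$-convergence of $F$, we have $\lambda_2(\Omega_n)\to\lambda_2(\Omega)$. So every point of $\mathcal K$ is at least $\lambda_2(\Omega)$. By (G), $\lambda_2(\Omega_n)$ is the level of a well, so it lies in $\mathcal K_n$. Therefore $\lambda_2(\Omega)\in\mathcal K$, and $\lambda_2(\Omega)=\min\mathcal K$. ∎
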